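\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title{Finite state sums for chiral Chern--Simons invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct finite local state sums on triangulated $3$-manifolds which compute Reshetikhin--Turaev invariants of chiral modular categories. For every prime $\ell\geq5$, one state sum gives the $SO(3)$ invariant at an $\ell$-th root of unity, multiplied by an abelian factor and by a root of unity. A second one gives exactly a fixed power of the $SO(3)$ invariant. No power of the underlying category is a Drinfeld centre, so these theories lie outside the range of the Turaev--Viro construction. The state sums are tensor networks of super vector spaces, built from matrix factorizations of $x^\ell$. Chain homotopies take the place of the separability identities on which the usual state sums rest.
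\end{abstract}

\noindent{\small Mathematics Subject Classification (2020): 57R56, 57K31, 57K16, 18M20, 81T25.}

\section{Introduction}

There are two standard constructions of three-dimensional Topological Quantum Field Theories (TQFTs). The state sum of Turaev--Viro and Barrett--Westbury~\cite{TV,BW} starts from a spherical fusion category and contracts finite tensors placed on the simplices of a triangulation. The construction of Reshetikhin--Turaev~\cite{RT,Tu} starts from a modular category $\M$ and computes an invariant $Z_\M(X)$ from a surgery presentation of the $3$-manifold $X$. The first construction is local and the second is more general: the Turaev--Viro theories are the Reshetikhin--Turaev theories of Drinfeld centres~\cite{TVi}. For the modular categories of Chern--Simons theory, the Turaev--Viro state sum yields only $|Z_\M(X)|^2$. We call $\M$ \emph{chiral} if it is not a Drinfeld centre.

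Which TQFTs can be obtained from a state sum? Lauda and Pfeiffer~\cite{LP} showed that in dimension two, the strongly separable algebra that enters the state sum is the state space of an interval with coloured ends. They asked for the algebraic structures that give state sums in higher dimensions, following the dimensional ladder of Crane and Frenkel~\cite{CF}. Their result ties state sums to boundary conditions, and in dimension three this suggests an obstruction, because chiral theories have no topological boundary condition in the semisimple setting~\cite{FT}. Bauer, Eisert and Wille~\cite{BEW} explain how the usual form of a state sum produces such a boundary. They propose tensor networks that depend on larger neighbourhoods as a possible way to reach chiral theories. As far as we know, no exact finite state sum for a chiral theory has been found.

In the present article, we construct such state sums. By a \emph{triangulation} we mean a finite simplicial complex with a total order on its vertices.

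\begin{defn}\label{def_local}
A \emph{local state sum} assigns the following data to each triangulation $K$ of a closed oriented $3$-manifold: a finite-dimensional super vector space $E_{\sigma\tau}$ for each pair of simplices $\sigma\subsetneq\tau$, and a homogeneous tensor
\[
 t_\sigma\in\bigotimes_{\tau\supsetneq\sigma}E_{\sigma\tau}\otimes\bigotimes_{\rho\subsetneq\sigma}E_{\rho\sigma}^\ast
\]
for each simplex $\sigma$. These data must depend only on the oriented and ordered subcomplex within a fixed distance of $\sigma$. The \emph{partition function} $Z(K)$ is the contraction of all the tensors. If odd tensors occur, it is defined up to sign.
\end{defn}

Every $3$-manifold has a triangulation whose valences are below a universal bound~\cite{CT}. On such triangulations only finitely many different spaces and tensors occur. Then $Z(K)$ is a sum, over colourings by a fixed finite set, of products of local weights and Koszul signs.

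Let $\ell\geq5$ be a prime and $q$ a primitive $\ell$-th root of unity. Let $\M$ be the modular category of integer spin representations of $U_q(\mathfrak{sl}_2)$. For $\ell=5$, this is the Fibonacci category or one of its Galois conjugates. We use the usual signature correction and normalize $Z_\M$ by $Z_\M(S^2\times S^1)=1$. Put $r(X)=\dim H^1(X;\Fl)$.

\begin{thm}\label{thm_main}
There are local state sums $Z$ and $Z'$ such that, for every triangulation $K$ of every closed connected oriented $3$-manifold $X$,
\begin{align}
 Z(K)&=\zeta(K)\,Z_\M(X)\,\ell^{(r(X)-1)/2}\qquad\text{with }\zeta(K)^{4\ell}=1,\label{eq_main1}\\
 Z'(K)&=Z_\M(X)^{16\ell}.\label{eq_main2}
\end{align}
All tensors of $Z'$ are even.
\end{thm}

Up to a root of unity, the last factor in~\eqref{eq_main1} is the invariant of an abelian theory with $\ell$ simple objects. Some phase ambiguity is to be expected there because of the framing anomaly. Equation~\eqref{eq_main2} has no ambiguity. The class of $\M$ in the Witt group has infinite order~\cite[\S6.4]{DMNO}, so $\M^{\boxtimes N}$ is chiral for every $N\geq1$. In particular, \eqref{eq_main2} is an exactly triangulation-independent finite state sum for a chiral theory.

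The method is to give up separability. To a surface with a graph on it, we assign a complex which is a tensor product over the edges and vertices of the graph, and whose differential is a sum of local terms. The Reshetikhin--Turaev space appears in its homology. Opening a hole is then a quasi-isomorphism onto a summand, which is our version of the `bubble move' of~\cite{LP}. Cutting along a curve can be inverted, on a summand, by a chain map supported near that curve. The complexes are infinite-dimensional, but a triangulation calls for only four layers of local maps, and so only bounded degrees occur.

Several ingredients are familiar. The spaces attached to graphs come from Hopf algebraic lattice gauge theory~\cite{AGS,Ki,MV} and stated skein theory~\cite{Le}. The stable category of the Taft algebra was studied by Khovanov~\cite{Kh}, and we glue matrix factorizations in the manner of Khovanov and Rozansky~\cite{KR}. The closest earlier construction is Kuperberg's invariant~\cite{Ku} for the Borel part of the small quantum group. It equals the Hennings invariant of the double~\cite{CC}, and the Hennings invariant of the small quantum group is $|H_1(X;\mathbb Z)|$ times the $SO(3)$ invariant~\cite{CKS}. However, it vanishes when $b_1(X)>0$, and it uses a Heegaard diagram with a single $0$-handle, which is a global choice. Shadow and chain-mail formulas~\cite{Tu,Ro} express $Z_\M(X)$ through an auxiliary $4$-manifold. They are not local on $X$ either.

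The article has three further sections. Section~\ref{sec_alg} contains the algebra. In Section~\ref{sec_surf}, we define the complex of a surface and prove the local cutting property. In Section~\ref{sec_sum}, we define the state sums and compute their values.

\section{The Borel Algebra}\label{sec_alg}

We work over $k=\mathbb Q(e^{2\pi i/4\ell})$ and extend scalars to $\mathbb C$ when convenient. The field $k$ contains $\sqrt\ell$, the number $\DD=Z_\M(S^3)^{-1}$, and all values of $Z_\M$. Put $\omega=q^2$. We write $a\doteq b$ if $a$ and $b$ differ by a root of unity.

\subsection{Central objects}

Let $B$ be the Hopf algebra with generators $g,x$ and
\[
 g^\ell=1,\qquad gx=\omega xg,\qquad \Delta g=g\otimes g,\qquad \Delta x=x\otimes1+g\otimes x .
\]
The element $y=x^\ell$ is central and primitive, and $B/(y)$ is the Taft algebra. We grade $B$ by $\deg x=2$ and $\deg g=0$. A vector has \emph{weight} $m\in\Fl$ if $g$ acts on it by $\omega^m$.

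Let $\C$ be the category of finite-dimensional $B$-modules on which $x$ is nilpotent. It is pivotal, with pivot $g^{-1}$. We read diagrams so that a small anticlockwise circle coloured by $Y$ has the value $\tr_Y(g^{-1})$. Note that $\C$ is not spherical. We need two kinds of objects of its Drinfeld centre.

The first is the one-dimensional module $J$ of weight $1$, whose half-braiding $J\otimes Y\to Y\otimes J$ is given by $g^{-1}$. Its self-braiding is $\omega^{-1}$, and $J^{\otimes\ell}$ is the unit of the centre.

The second comes from the ribbon category $\T$ of tilting modules with even weights for Lusztig's form of $U_q(\mathfrak{sl}_2)$. The category $\M$ is the quotient of $\T$ by the morphisms that factor through negligible modules~\cite{An}. Its simple objects are $V_0,V_2,\dots,V_{\ell-3}$, where $V_j$ has rank $j+1$. Negligible modules are summands of tensor multiples of the Steinberg module, so they are free over $k[E]/(E^\ell)$.

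Restriction along $x\mapsto E$, $g\mapsto K$ is a pivotal functor $\T\to\C$, and it lifts to a braided functor into the centre. Indeed, the quasi-$R$-matrix is a sum of terms $F^{(n)}\otimes E^n$ with Laurent polynomial coefficients~\cite[\S4.1]{Lu}. Of the braiding and its inverse, take the one in which $F^{(n)}$ acts on the object of $\T$ and $E^n=x^n$ acts on the object of $\C$. The identities required of a half-braiding hold over the ring of Laurent polynomials and involve only $E$ and $K$ on the latter object, so they remain valid here. The half-braiding of an object of $\T$ with $J$ is given by $g$. Hence $J$ has trivial double braiding with $\T$.

\subsection{Tate complexes}

Let $\Lambda=k\oplus k\xi$, where $\xi$ is an odd variable of weight $1$ and degree $2-\ell$. For a $B$-module $N$, consider the odd operators
\begin{equation}\label{eq_D}
 D=x\,\partial_\xi+x^{\ell-1}\xi,\qquad \Xi=\partial_\xi-x^{\ell-2}\xi
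\end{equation}
on $N\otimes\Lambda$. The operator $D$ has degree $\ell$, preserves the total weight, and satisfies $D^2=y$. The operator $\Xi$ lowers the weight by one and anticommutes with $D$.

If $y$ acts as zero on $N$, we write $T(N)=\bigoplus_mT_m(N)$ for the homology of $D$, decomposed by total weight. Short exact sequences of such modules give long exact sequences. Call $N$ \emph{free} if it is free over $k[x]/(x^\ell)$, that is, projective over the Taft algebra. Tensor multiples of free modules are free, and $T$ vanishes on them. If $N$ is a single Jordan block of $x$ of length less than $\ell$, then $\dim T(N)=2$. Finally, $T_m(J^{\otimes n})$ is one-dimensional for $m\in\{n,n+1\}$ and zero otherwise.

Let $B^{\rm ad}$ be $B$ with the adjoint action. It is the direct sum of the submodules $B_\lambda=k[x]g^\lambda$ for $\lambda\in\Fl$.

\begin{lem}\label{lem_ad}
\begin{enumerate}
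\item $B_\lambda$ is the direct sum of a free module and the Jordan block $B_\lambda^0$ generated by $g^\lambda$. This block has length $j+1$, where $0\leq j<\ell$ and $j\equiv-\lambda$.
\item $B_0^0=k\cdot1$. The space $T(B_2^0)$ is spanned by $g^2$ in weight $0$ and $\Xi g^2$ in weight $-1$. Moreover, $T_m(N\otimes B_2)\cong T_m(N\otimes J^{-1})$ with a shift of parity.
\item For $Y\in\C$, the operator $(\mathrm{id}\otimes\tr_Y(g^{-1}\,\cdot\,))\circ\Delta$ acts on $B_\lambda$ by the scalar $\tr_Y(g^{\lambda-1})$. This scalar is $\omega^{\lambda-1}$ for $Y=J$. For $Y=V_2$, it equals $\dim V_2=\omega+1+\omega^{-1}$ if and only if $\lambda\in\{0,2\}$.
\end{enumerate}
\end{lem}

\begin{proof}
The adjoint action of $x$ sends $x^ng^\lambda$ to $(1-\omega^{n+\lambda})x^{n+1}g^\lambda$, and $x^ng^\lambda$ has weight $n$. This gives (1) and the first two claims of (2). The last claim of (2) follows from the exact sequence $0\to J^{-1}\to P\to B_2^0\to0$, where $P$ is the free block generated in weight $0$. For (3), the trace vanishes on $x^ng^\mu$ when $n>0$. So only the term $x^ng^\lambda\otimes g^\lambda$ of $\Delta(x^ng^\lambda)$ contributes.
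\end{proof}

\subsection{Factorizations}

Let $\mathfrak m\subset B^{\otimes n}$ be the ideal generated by $x_1,\dots,x_n$. A \emph{factorization} is a graded projective $B^{\otimes n}$-module, bounded below, with a linear endomorphism $D$ of degree $\ell$ such that $D^2=-\sum_iy_i$. Modulo $\mathfrak m$, it is a complex.

\begin{lem}\label{lem_mf}
A degree zero morphism of factorizations which is a quasi-isomorphism modulo $\mathfrak m$ is a $B^{\otimes n}$-linear homotopy equivalence.
\end{lem}

\begin{proof}
Let $C$ be its cone. The complex $C/\mathfrak mC$ is acyclic, and $B^{\otimes n}/\mathfrak m$ is semisimple. So there is a linear contraction of degree $-\ell$, which lifts to an endomorphism $h$ of $C$. Then $u=Dh+hD$ has degree zero and is the identity modulo $\mathfrak m$. Since $C$ is bounded below, $u-1$ is nilpotent in each degree, and so $u$ is invertible. Since $D^2$ is central, $u$ commutes with $D$. Thus $hu^{-1}$ contracts $C$.
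\end{proof}

\section{Complexes of Surfaces}\label{sec_surf}

\subsection{Networks and spines}

A \emph{marked surface} is a compact oriented surface $S$ with a finite set $\V\subset\partial S$ that meets every component of $S$. We call the boundary circles \emph{holes}. A \emph{network} is a $\C$-coloured graph in $S$ whose strands may end at the marked points. At each marked point $v$, it carries a vector in the tensor product of the colours ending there.

Let $\mathrm{Sk}(S,\V)$ be the span of the networks, modulo multilinearity, evaluation in discs, and absorption of a morphism next to a marked point into the vector there. The algebra $B$ acts on the vector at each marked point, and these actions commute. We write $x_v$, $y_v$ for the operators at $v$. The automorphisms $x\mapsto tx$ of $B$ induce a grading.

A \emph{spine} is a graph $\Gamma\subset S$ with vertex set $\V$ onto which $S$ deformation retracts. Conversely, a thickened ribbon graph is a marked surface once a corner has been chosen at each vertex. Let $\mathcal O$ be the graded dual of $B$, which is the span of the matrix coefficients of $\C$.

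\begin{prop}
A spine with $e$ oriented edges gives an isomorphism $\mathrm{Sk}(S,\V)\cong\mathcal O^{\otimes e}$.
\end{prop}

\begin{proof}
The arcs dual to the edges cut $S$ into discs with one marked point each. Put a network in general position and evaluate it in each disc. This gives an element of $\bigotimes_i(Y_i^\ast\otimes Y_i)$, where $Y_i$ is the product of the colours crossing the $i$-th arc, and hence a tensor product of matrix coefficients. Moving a morphism across an arc is the relation that defines $\mathcal O$ as a coend. The inverse map draws one strand along each edge.
\end{proof}

We work with the graded dual $M(S,\V)$ of $\mathrm{Sk}(S,\V)$. It does not depend on a spine, but each spine identifies it with $B^{\otimes e}$. The action at $v$ is then given by the iterated coproduct, which acts by left or right multiplication on the edges ending at $v$, with the antipode inserted as required. The two ends of an edge contribute $y$ and $-y$, so $\sum_vy_v=0$.

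Take one copy of $\Lambda$ and of the operator~\eqref{eq_D} for each $v\in\V$, and define
\[
 C(S,\V)=\bigl(M(S,\V)\otimes\Lambda^{\otimes\V}\bigr)^{\text{weight $0$ at every }v},\qquad D=\sum_{v}D_v .
\]
The $D_v$ anticommute, so $D^2=\sum_vy_v=0$. The complex is bounded below and finite-dimensional in each degree. In some proofs, we also prescribe non-zero weights at the marked points.

Suppose that $S'$ is $S$ itself, or is obtained from $S$ by making holes or by cutting along curves, and that $\V'\subseteq\V$. Networks in $(S',\V')$ are networks in $(S,\V)$. Dually, there is a map $M(S,\V)\to M(S',\V')$, which factors through the coinvariants at the points of $\V\setminus\V'$. Discarding the terms that contain $\xi_v$ for such a point $v$, we obtain a chain map
\[
 C(S,\V)\longrightarrow C(S',\V').
\]
We call these maps \emph{restrictions}. They are functorial.

\begin{lem}\label{lem_erase}
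If $\V'\subseteq\V$ meets every component of $S$, the restriction $C(S,\V)\to C(S,\V')$ is a quasi-isomorphism. The same holds with arbitrary weights at the points of $\V'$.
\end{lem}

\begin{proof}
It suffices to erase one point $v$. Choose a spine in which $v$ is univalent. Then $M(S,\V)=B\otimes M(S,\V')$, the action at $v$ is the regular one, and the restriction applies the counit to $B$. Its kernel is $N\xi_v\oplus x_vN$, where $N$ is the part without $\xi_v$ and of weight $-1$ at $v$. The component $x_v\partial_{\xi_v}$ of $D$ maps the first summand isomorphically onto the second. If $h$ is its inverse, then $Dh+hD$ is unipotent. So the kernel is acyclic.
\end{proof}

\subsection{Line operators and holes}

A closed ribbon graph in $S\times[0,1]$, coloured by central objects, acts on $\mathrm{Sk}(S,\V)$: lay it over a network and use the half-braidings at the crossings. Dually, it acts on $C(S,\V)$ by a chain map of degree zero. This map commutes with every restriction to a surface that contains the graph.

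For an oriented embedded multicurve $\gamma$, let $A_\gamma$ be the operator with colour $J$. For a simple closed curve $\gamma$, let $W_\gamma$ be the operator with colour $V_2$. The $A$'s commute with all $\T$-coloured graphs, and $A_\gamma^\ell=1$. Since $J$ is invertible, creating a small circle, performing a saddle move and smoothing a crossing each multiply the operator by $\omega^{\pm1}$. A small anticlockwise circle has the value $\omega^{-1}$. It follows that
\begin{equation}\label{eq_euler}
 A_{\partial P}=\omega^{-\chi(P)}
\end{equation}
for every compact subsurface $P$ of the interior of $S$.

We can also lay a $J$-coloured \emph{arc} between two marked points over a network. This gives an automorphism of $M(S,\V)$ which shifts the weights at the two ends by $+1$ and $-1$. It commutes with each $x_v$ up to a power of $\omega$, which can be absorbed by rescaling $\xi_v$. It commutes with $W_\gamma$, and it commutes with $A_\gamma$ up to a factor $\omega^{\pm2}$ for each crossing.

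For a hole, let $\gamma$ run anticlockwise around it. We call the eigenspace $A_\gamma=\omega^{\lambda-1}$ the summand of $C(S,\V)$ on which the hole has \emph{type} $\lambda$.

\begin{lem}\label{lem_hole}
Let $S'$ be obtained from $S$ by making a new hole.
\begin{enumerate}
\item The restriction $C(S,\V)\to C(S',\V)$ is a quasi-isomorphism onto the summand on which the new hole has type $0$.
\item On the homology of a summand on which some hole has type $0$ or $2$, a loop around that hole coloured by $Y\in\T$ acts by $\dim Y$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $S$ is connected and, by Lemma~\ref{lem_erase}, that it has one marked point. Add to a spine of $S$ a loop that encircles only the new hole. Then $M(S',\V)=M(S,\V)\otimes B^{\rm ad}$ as a $B$-module, and the restriction is $m\mapsto m\otimes1$. A loop around the hole acts on the last factor by the operator of Lemma~\ref{lem_ad}(3). So the summand of type $\lambda$ corresponds to $B_\lambda$. Claim (1) follows because $B_0$ is the sum of $k\cdot1$ and a free module.

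For a hole without marked points, claim (2) follows from $\tr_Y(g^{\pm1})=\dim Y$. In general, use (1) to make a further hole, and use Lemma~\ref{lem_erase} to move the marked points there.
\end{proof}

\subsection{Cutting along a curve}

Let $\gamma$ be an oriented simple closed curve in $S$, and let $S'$ be $S$ cut along $\gamma$. Assume that every component of $S'$ has a marked point. We write $C(S,\V)^\gamma$ for the joint generalized eigenspace
\begin{equation}\label{eq_sector}
 A_\gamma=\omega^{-1},\qquad W_\gamma=\dim V_2 .
\end{equation}
It is a direct summand, since the two operators commute and preserve the finite-dimensional graded pieces. The restriction maps it into the summand $C(S',\V)^\gamma$ on which the new hole of the right-hand side has type $0$ and the new hole of the left-hand side has type $2$.

We show that this map has a local homotopy inverse. Let $R$ be an annulus with core $\gamma$. Divide its marked points into \emph{inner points} and \emph{legs}, with at least one inner point on each boundary circle. Define $C(R)$ as before, except that we adjoin $\xi_v$, impose weight zero, and sum the $D_v$ only at the inner points. Then $D^2=-\sum_{\rm legs}y_v$. A spine in which the legs are univalent shows that $C(R)$ is a factorization over $B^{\otimes\rm legs}$. So is its summand $C(R)^\gamma$. The same applies to the cut surface $R'$, which consists of two annuli.

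\begin{prop}\label{prop_cut}
The restriction $C(R)^\gamma\to C(R')^\gamma$ is a $B^{\otimes\rm legs}$-linear homotopy equivalence.
\end{prop}

\begin{proof}
By Lemma~\ref{lem_mf}, we may divide by the images of $x_v$ at the legs and check the map on homology. The quotient splits according to the weights at the legs.

Choose inner points $v_r$ and $v_l$ on the right and left boundary circles. Using $J$-coloured arcs parallel to the boundary, transfer the weight of each leg to $v_r$ or $v_l$. These arcs avoid $\gamma$, so they commute with the restriction and with~\eqref{eq_sector}. At a leg of weight zero, we have taken coinvariants, which simply erases that marked point. Lemma~\ref{lem_erase} erases the remaining inner points. We may therefore assume that $v_r$ and $v_l$ are the only marked points, and that they carry arbitrary weights $m_r$ and $m_l$. We take the direct sum over all these weights.

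The homology of the target is $T(B_0)\otimes T(B_2)$. By Lemma~\ref{lem_ad}, it has dimension $4$, with two dimensions at $m_l=0$ and two at $m_l=-1$.

Next consider the source. At $m_l=0$, we can erase $v_l$, which leaves the Tate complex of $B^{\rm ad}$. Condition~\eqref{eq_sector} selects $B_0$, so this part has two-dimensional homology. For general $m_l$, we use arcs across $\gamma$ to move the weight to $v_r$. This replaces~\eqref{eq_sector} by the conditions $A_\gamma=\omega^{-1\pm2m_l}$ and $W_\gamma=\dim V_2$ on $B^{\rm ad}$. By Lemma~\ref{lem_ad}(3), they are satisfied for exactly two values of $m_l$, which select $B_0$ and $B_2$. Hence the homology of the source has dimension $4$ as well.

It remains to prove surjectivity. At $m_l=0$, follow the restriction by the chain map that discards $\xi_{v_l}$ and evaluates on the empty network in the left annulus. The composite erases $v_l$ and shrinks $R$ to its right half. It is a quasi-isomorphism by Lemma~\ref{lem_erase}. So the map on homology is injective at $m_l=0$, and it is bijective there by the dimension count. The operator $\Xi$ at $v_l$ commutes with the restriction and with the line operators. By Lemma~\ref{lem_ad}(2), it maps the part $m_l=0$ of the target onto the part $m_l=-1$. Thus the map is surjective.
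\end{proof}

\begin{cor}\label{cor_cut}
Let $\gamma$ be an embedded cycle in a spine of $S$, with marked points on both sides. Suppose that every other edge has at most one end on $\gamma$. Then the restriction $C(S,\V)^\gamma\to C(S',\V)^\gamma$ is a homotopy equivalence. It has a homotopy inverse which acts only on the tensor factors that belong to $\gamma$ and to the edges touching $\gamma$.
\end{cor}

\begin{proof}
The cycle and these edges form an annulus $R$, whose legs are the outer ends of the edges. A $B^{\otimes\rm legs}$-linear map commutes with the actions at all marked points off $\gamma$. So the inverse and the homotopies of Proposition~\ref{prop_cut} extend by the identity on the other factors.
\end{proof}

\subsection{Closed surfaces}

Let $\Sigma$ be a closed oriented surface with a finite set $Q$ of points, called \emph{charges}. Choose a finite set $P\subset\Sigma\setminus Q$ that meets every component. Blow up the points of $P\cup Q$ to holes, and choose marked points on the holes of $P$. We define $\HH(\Sigma,Q)$ to be the homology of the summand on which the holes of $P$ have type $0$ and those of $Q$ have type $2$.

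This space is canonical. If two choices have disjoint sets $P$, we compare them through their union by Lemmas~\ref{lem_erase} and~\ref{lem_hole}. These isomorphisms are transitive, because restrictions are functorial. Two arbitrary choices are compared through a third that is disjoint from both.

Orientation preserving diffeomorphisms of $(\Sigma,Q)$ act on $\HH(\Sigma,Q)$. An isotopy is a product of isotopies each of which is stationary near some set $P$, and such an isotopy acts trivially on networks. So the action factors through the mapping class group. For connected $\Sigma$, this group has finite abelianization (see~\cite{Bi} for genus zero and~\cite{Ko} for positive genus). Consequently,
\begin{equation}\label{eq_det}
 \text{every mapping class acts on $\HH(\Sigma,Q)$ with determinant a root of unity.}
\end{equation}

Let $\gamma\subset\Sigma\setminus Q$ be an oriented simple closed curve. Cut along it and cap off, and put a new charge in the cap of the left-hand side. Call the result $(\Sigma_\gamma,Q_\gamma)$. Corollary~\ref{cor_cut} gives an isomorphism
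\begin{equation}\label{eq_cutiso}
 \HH(\Sigma,Q)^\gamma\xrightarrow{\ \cong\ }\HH(\Sigma_\gamma,Q_\gamma).
\end{equation}
It is natural under diffeomorphisms, and the isomorphisms for disjoint curves commute.

We call a sphere \emph{admissible} if its number of charges is $1$ modulo $\ell$.

\begin{prop}\label{prop_sphere}
The space $\HH$ of an admissible sphere is one-dimensional. One can choose generators of these lines, defined up to roots of unity, which are preserved by diffeomorphisms, and by~\eqref{eq_cutiso} whenever both resulting spheres are admissible.
\end{prop}

\begin{proof}
Let there be $n\equiv1$ charges, and take one point $P$ with one marked point. By~\eqref{eq_euler}, the types of the holes of a sphere add up to $2$. So the hole at $P$ automatically has type $2-2n=0$. Lemma~\ref{lem_ad}(2) now gives $\HH=T_0(B_2^{\otimes n})\cong T_0(J^{-n})$, which is one-dimensional.

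Choose a generator $z_a$ for the sphere with $1+a\ell$ charges, for each $a\geq0$. By~\eqref{eq_det}, it determines a generator for every such sphere, up to a root of unity. Cutting gives $z_{a+b}\mapsto c(a,b)\,z_a\otimes z_b$, where $z_b$ belongs to the left-hand side. By naturality, the class of $c(a,b)$ in $k^\times/\text{torsion}$ depends only on $a$ and $b$. Cutting along two nested curves in either order gives
\[
 c(a,b+d)\,c(b,d)\doteq c(a+b,d)\,c(a,b).
\]
Every $2$-cocycle on the free monoid $\mathbb N$ is a coboundary. So we can rescale the $z_a$ to obtain $c\doteq1$.
\end{proof}

We use the following standard fact~\cite{Wa} (see~\cite{Si} for the Kauffman bracket version). For a modular category $\M$ and a closed connected surface $\Sigma$, the skein algebra of $\M$-coloured graphs in $\Sigma\times[0,1]$ acts on the Reshetikhin--Turaev space $Z_\M(\Sigma)$, and this action identifies it with $\End Z_\M(\Sigma)$.

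\begin{prop}\label{prop_skein}
For connected $\Sigma$, the $\T$-coloured graphs induce an action of this skein algebra on $\HH(\Sigma,Q)$.
\end{prop}

\begin{proof}
Use a single marked point. Suppose that a graph has a strand coloured by a negligible module $Y$. Cut this strand and drag its two ends to the marked point. This factors the operator, by $B$-linear maps, through a tensor product of $M(S,\V)$ with $Y$ and its dual. That module is free, so the operator is zero on homology. Hence the action depends only on the $\M$-coloured graph in the surface with holes.

By Lemma~\ref{lem_hole}(2), the loop around any hole with the Kirby colour $\DD^{-2}\sum_j\dim(V_j)V_j$ acts as the identity. A strand can be slid over this loop, and hence across the hole. So the action depends only on the graph in $\Sigma\times[0,1]$.
\end{proof}

\section{State Sum Construction}\label{sec_sum}

The plan is as follows. A triangulation gives a Heegaard surface with two systems of curves. The first system cuts the surface into spheres, one for each vertex. We take the generators of Proposition~\ref{prop_sphere} on these spheres and join them by the local inverses of Corollary~\ref{cor_cut}, one for each edge. We then cut along the second system, with one curve for each triangle, and evaluate on the resulting spheres, one for each tetrahedron. All four steps are local at the chain level. We compute their composite on homology.

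\subsection{The Heegaard surface}\label{sec_heeg}

Let $K$ be a triangulation of a closed connected oriented $3$-manifold $X$, with $n_i$ simplices of dimension $i$. Let $U_\alpha$ be a regular neighbourhood of the $1$-skeleton and $U_\beta$ the complementary handlebody. Their common boundary $\Sigma$ has genus $h=n_1-n_0+1$. Reversing the orientation convention for $\Sigma$ exchanges $Z_\M(\Sigma)$ with its dual. We fix the convention so that the simple module of the algebra in Proposition~\ref{prop_skein} is the space that contains the vector $Z_\M(U_\alpha)$.

Each edge $e$ has a meridian $\alpha_e\subset\Sigma$, and each triangle $f$ meets $\Sigma$ in a curve $\beta_f$. We orient these curves using the vertex order. Together they form a $4$-valent graph $\Gamma_0$ with $3n_2$ crossings. Its complementary regions are hexagons, one for each vertex of each tetrahedron.

Use the vertex order to select one arc on each curve. Let $\theta$ be the $\Fl$-valued $1$-cochain on $\Gamma_0$ which is $1$ on the selected arcs and $0$ on the others. In each hexagon $H$, place $n_H\in\{0,\dots,\ell-1\}$ charges, where
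\begin{equation}\label{eq_charges}
 2n_H\equiv-\tfrac12-\theta(\partial H)\pmod\ell .
\end{equation}
Let $Q$ be the set of these charges, and write $\HH=\HH(\Sigma,Q)$.

\begin{lem}\label{lem_adm}
Cutting along all the $\alpha$-curves, or along all the $\beta$-curves, produces admissible spheres.
\end{lem}

\begin{proof}
Consider one planar piece, with $n$ charges. Suppose that it lies to the left of $a$ of its boundary curves and to the right of $b$ of them. Regard the hexagons as right-angled. By Gauss--Bonnet, the sum of $-\frac12$ over the hexagons of the piece is its Euler characteristic $2-a-b$. The value of $\theta$ on its boundary is $a-b$. So~\eqref{eq_charges} gives $2n\equiv2-2a$. After cutting, the sphere has $n+a\equiv1$ charges.
\end{proof}

We next normalize the abelian line operators. Give a neighbourhood $S_0$ of $\Gamma_0$ a flat metric in which the $\alpha$- and $\beta$-curves are geodesics meeting at right angles. For a multicurve $\gamma\subset S_0$, let $\rho(\gamma)\in\frac14\mathbb Z$ be its total curvature divided by $2\pi$, and put
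\[
 \hat A_\gamma=\omega^{\rho(\gamma)+\theta(\gamma)}A_\gamma ,
\]
where the exponent is read in $\Fl$. This operator is unchanged by small circles and saddle moves. It therefore depends only on the class of $\gamma$ in $H_1(S_0;\Fl)$. Smoothing crossings gives
\[
 \hat A_c\hat A_{c'}=\omega^{\pm c\cdot c'}\hat A_{c+c'} ,
\]
with a fixed sign. For a hexagon $H$, we have $\rho(\partial H)=\frac32$, and~\eqref{eq_euler} gives $A_{\partial H}=\omega^{2n_H-1}$ on $\HH$. So $\hat A_{\partial H}=1$ by~\eqref{eq_charges}. Hence the $\hat A_c$ define an action on $\HH$ of the Heisenberg group of $H_1(\Sigma;\Fl)$. Every operator $A_\gamma$ on $\HH$ is a scalar multiple of some $\hat A_c$.

Let $\W$ be the corresponding irreducible representation, of dimension $\ell^h$. The two curve systems span Lagrangian subspaces $L_\alpha,L_\beta\subset H_1(\Sigma;\Fl)$, and $\dim(L_\alpha\cap L_\beta)=r(X)$. Each Lagrangian fixes a unique line in $\W$. For $\gamma=\alpha_e$ or $\gamma=\beta_f$, the condition $A_\gamma=\omega^{-1}$ of~\eqref{eq_sector} says that $\hat A_\gamma=1$.

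Let $\HH^\alpha\subseteq\HH$ be the subspace on which~\eqref{eq_sector} holds for all $\alpha$-curves. By~\eqref{eq_cutiso}, Lemma~\ref{lem_adm} and Proposition~\ref{prop_sphere}, it is a line. It has a generator $z(\alpha)$, which cutting sends to the tensor product of the chosen generators. Define $\HH^\beta$ and $z(\beta)$ in the same way, and let $\Pi_\beta$ be the spectral projection onto $\HH^\beta$.

\begin{prop}\label{prop_struct}
We have $\HH\cong Z_\M(\Sigma)\otimes\W$ as a module over the line operators. The line $\HH^\alpha$ is the product of the line spanned by the handlebody vector of $U_\alpha$ and the line fixed by $L_\alpha$. The same holds for $\beta$.
\end{prop}

\begin{proof}
The commuting matrix algebras $\End Z_\M(\Sigma)$ and $\End\W$ act on $\HH$. So $\HH$ is a direct sum of copies of $Z_\M(\Sigma)\otimes\W$. On $Z_\M(\Sigma)$, the operator $W_\gamma$ acts by $\omega^{j+1}+1+\omega^{-j-1}$ on the part with colour $V_j$ through $\gamma$. This equals $\dim V_2$ only for $j=0$. So in each copy, the conditions~\eqref{eq_sector} for all $\alpha$-curves single out the stated line. Since $\dim\HH^\alpha=1$, there is exactly one copy.
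\end{proof}

\subsection{Defining the state sum}

Form a graph $\Gamma$ from $\Gamma_0$ as follows. Subdivide each arc by two new vertices. For each charge, attach an edge at one of the new vertices of its hexagon, ending in a loop around the charge. The thickening $S$ of $\Gamma$ has one hole for each charge and one further hole for each hexagon. The latter holes form the set $P$.

Put a marked point at every vertex of $\Gamma$, facing a hole of $P$. At the two new vertices of an arc, choose opposite sides. All these choices are made by fixed local rules in terms of the vertex order.

Each $\alpha_e$ satisfies the hypotheses of Corollary~\ref{cor_cut}, and the annuli of different $\alpha$-curves have no tensor factor in common. The same is true of the $\beta$-curves. Cutting $S$ along the $\alpha$-curves gives a piece $S_v$ for each vertex $v$ of $K$. Cutting along the $\beta$-curves gives a piece $S_\tau$ for each tetrahedron $\tau$.

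\begin{defn}\label{def_sum}
We assign the following maps to the simplices of $K$.
\begin{enumerate}
\item[(0)] To a vertex $v$, a homogeneous cycle in $C(S_v)$ which has the prescribed hole types and represents the generator of Proposition~\ref{prop_sphere}.
\item[(1)] To an edge $e$, the homotopy inverse of Proposition~\ref{prop_cut} for $\alpha_e$, extended by zero on the other summands.
\item[(2)] To a triangle $f$, the projection onto the summand~\eqref{eq_sector} for $\beta_f$, followed by the restriction to the cut annulus.
\item[(3)] To a tetrahedron $\tau$, a homogeneous cocycle on $C(S_\tau)$ which takes the value $1$ on the generator of Proposition~\ref{prop_sphere}.
\end{enumerate}
Each choice is made once for each isomorphism type of local configuration. We extend the maps to the full tensor products of copies of $B$ and $\Lambda$ by first projecting onto weight zero. The composite of the four layers is a number $Z_0(K)$.
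\end{defn}

\begin{lem}
$Z_0$ is the partition function of a local state sum.
\end{lem}

\begin{proof}
Every tensor factor $B$ or $\Lambda$ is produced by the map of one simplex and consumed by the map of a simplex of higher dimension. By construction, these two simplices are incident. We collect the factors that pass from $\sigma$ to $\tau$ into a space $E_{\sigma\tau}$.

The factors $B$ are infinite-dimensional, but they can be truncated. The cycles of layer (0) have definite degrees, and the maps of layers (1) and (2) preserve degree. All factors are bounded below and finite-dimensional in each degree. So, layer by layer, the degrees that occur in $E_{\sigma\tau}$ are bounded in terms of the triangulation near $\sigma$ and $\tau$. Truncating at this bound does not change the composite.
\end{proof}

\subsection{The value of the state sum}

On homology, layers (0) and (1) produce $z(\alpha)$. Layers (2) and (3) apply $\Pi_\beta$ and read off the coefficient of $z(\beta)$. Thus
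\begin{equation}\label{eq_coeff}
 \Pi_\beta\,z(\alpha)\doteq Z_0(K)\,z(\beta).
\end{equation}
To evaluate this, we need to compare the normalizations of $z(\alpha)$ and $z(\beta)$.

We recall some facts about the Weil representation $\pi$ of the symplectic group of $H_1(\Sigma;\Fl)$ on $\W$~\cite{Ge}. The operators $\hat A_c\pi(s)$ generate a finite group, which we take to be unitary. Every operator that normalizes the Heisenberg group is a scalar multiple of one of them. In a Schr\"odinger basis, each of them is a partial Fourier transform multiplied on both sides by monomial matrices whose non-zero entries are roots of unity. So each matrix entry is zero or a root of unity times a power of $\ell^{-1/2}$.

Let $w_\beta\in\W$ be a unit vector fixed by $L_\beta$. Let $u_\alpha,u_\beta\in Z_\M(\Sigma)$ be the vectors of the two handlebodies, both oriented so that they have boundary $\Sigma$.

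\begin{prop}\label{prop_norm}
Scale the isomorphism of Proposition~\ref{prop_struct} so that $z(\beta)=u_\beta\otimes w_\beta$. Then
\[
 z(\alpha)\doteq u_\alpha\otimes\pi(s)w_\beta
\]
for a symplectic map $s$ with $sL_\beta=L_\alpha$.
\end{prop}

\begin{proof}
Choose $h$ of the $\alpha$-curves with connected complement, and likewise $h$ of the $\beta$-curves. Cutting along the chosen $\alpha$-curves gives a single sphere. The remaining $\alpha$-curves cut it successively into admissible spheres. By Proposition~\ref{prop_sphere}, $z(\alpha)$ is therefore the vector that corresponds to the generator of the single sphere, up to a root of unity. The same holds for $z(\beta)$.

There is a diffeomorphism $\varphi$ of $(\Sigma,Q)$ which takes the chosen $\beta$-curves to the chosen $\alpha$-curves and preserves their orientations. By naturality, $\varphi z(\beta)\doteq z(\alpha)$.

Conjugation by $\varphi$ moves the line operators by $\varphi$. The Reshetikhin--Turaev operator $Z_\M(\varphi)$ has the same effect on the skein algebra. Hence $\varphi$ acts on $\HH$ as $Z_\M(\varphi)\otimes u$, where $u$ normalizes the Heisenberg group. The determinant of $Z_\M(\varphi)$ is a root of unity, because the twists and the framing anomaly are roots of unity. By~\eqref{eq_det}, $\det u$ is a root of unity as well. Therefore $u\doteq\hat A_c\pi(s)$ for some $c$, where $s$ is the map induced by $\varphi$ on homology.

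Since $\varphi$ extends over the handlebodies, $Z_\M(\varphi)u_\beta\doteq u_\alpha$. Both $uw_\beta$ and $\pi(s)w_\beta$ are fixed by $L_\alpha$. This forces $c\in L_\alpha$, and so $uw_\beta\doteq\pi(s)w_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}, equation~\eqref{eq_main1}]
We evaluate~\eqref{eq_coeff} in the two tensor factors.

In $Z_\M(\Sigma)$, the covector of $U_\beta$ vanishes on the kernel of the projection onto $u_\beta$. Up to roots of unity, it takes the value $Z_\M(X)$ on $u_\alpha$ and the value $Z_\M(\#^hS^2\times S^1)=\DD^{h-1}$ on $u_\beta$. So this factor contributes
\begin{equation}\label{eq_rtpart}
 Z_\M(X)\,\DD^{1-h}.
\end{equation}

In $\W$, the contribution is the matrix entry $\langle w_\beta,\pi(s)w_\beta\rangle$. Its squared modulus is the trace of the product of the projections onto the lines fixed by $L_\alpha$ and by $L_\beta$. This trace is
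\[
 \ell^{-2h}\sum_{c\in L_\alpha,\ c'\in L_\beta}\tr(\hat A_c\hat A_{c'})=\ell^{-2h}\,\ell^{r(X)}\,\ell^h .
\]
The entry is therefore a root of unity times $\ell^{(r(X)-h)/2}$. Since $1-h=n_0-n_1$, we obtain
\[
 Z_0(K)\doteq Z_\M(X)\,\ell^{(r(X)-1)/2}\,(\DD\sqrt\ell)^{\,n_0-n_1}.
\]
To define $Z$, divide each vertex tensor by $\DD\sqrt\ell$ and multiply each edge tensor by it. All quantities lie in $k$, and the roots of unity in $k$ have order dividing $4\ell$. This proves~\eqref{eq_main1}.
\end{proof}

\subsection{Removing the abelian factor}

The abelian factor can be removed from four copies of the theory by summing over abelian lines.

\begin{proof}[Proof of Theorem~\ref{thm_main}, equation~\eqref{eq_main2}]
Choose $a,b\in\Fl$ with $a^2+b^2=-1$. The vectors $(1,0,a,b)$ and $(0,1,-b,a)$ span a totally isotropic plane $G\subset\Fl^4$. Take four copies of the network of Definition~\ref{def_sum}. Between layers (1) and (2), insert the chain map
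\begin{equation}\label{eq_gas}
 \sum_{c\in Z_1(\Gamma_0;G)}\hat A_{c^1}\otimes\hat A_{c^2}\otimes\hat A_{c^3}\otimes\hat A_{c^4}.
\end{equation}

This is again a local state sum. Indeed, $\hat A_{c^i}$ lays the appropriate power of $J$ along each arc of $\Gamma_0$, and multiplies by powers of $\omega$ that are determined by the values of $c^i$ at the individual arcs and crossings. The half-braiding of a power of $J$ is a power of $g$, so it acts on each crossed strand separately. Thus $\hat A_{c^i}$ is a tensor product of degree-preserving operators on the individual factors $B$, each depending only on the nearby values of $c^i$. We absorb these operators into the tensors of layers (0) and (1). The values of $c$ are carried by additional even indices between vertices and edges, and the cycle condition is imposed at each crossing.

The subspace $H_1(\Sigma;G)$ is Lagrangian in $H_1(\Sigma;\Fl)^4$. There are $\ell^{2+6n_2}$ cycles in~\eqref{eq_gas}. So on homology, \eqref{eq_gas} is $\ell^{2+6n_2}$ times the projection $\Pi_G$ onto the line in $\W^{\otimes4}$ that is fixed by $H_1(\Sigma;G)$.

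The operator $\pi(s)^{\otimes4}$ preserves this line and has finite order. Moreover, $H_1(\Sigma;G)$ meets $L_\beta^4$ in a subspace of dimension $2h$. The same trace computation as before gives
\[
 \bigl\langle w_\beta^{\otimes4},\Pi_G\,\pi(s)^{\otimes4}w_\beta^{\otimes4}\bigr\rangle
 \doteq\bigl\langle w_\beta^{\otimes4},\Pi_G\,w_\beta^{\otimes4}\bigr\rangle=\ell^{2h-4h}.
\]
By Proposition~\ref{prop_norm} and~\eqref{eq_rtpart}, the value of the new network is, up to a root of unity,
\[
 Z_\M(X)^4\,\DD^{4-4h}\,\ell^{2-2h+6n_2}=Z_\M(X)^4\,(\DD^4\ell^2)^{n_0-n_1}\,\ell^{6n_2}.
\]
We absorb the last two factors into the tensors of the vertices, edges and triangles. The result is a local state sum whose value is $Z_\M(X)^4$ times a root of unity in $k$.

Let $Z'$ be its $4\ell$-th tensor power. The tensors of $Z'$ are even. The Koszul sign from regrouping the odd tensors is trivial, because the exponent is divisible by $4$. Hence $Z'(K)=Z_\M(X)^{16\ell}$.
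\end{proof}

\begin{rem}
These state sums differ from those of Turaev--Viro type in three ways. Their tensors depend on a neighbourhood of a simplex, and the number of colours is allowed to grow with the valence. They contain odd variables, and no reflection positivity is claimed. Finally, the local identities behind them hold only up to chain homotopy, so we do not claim that the tensors satisfy the Pachner equations entry by entry. It is the closed partition function~\eqref{eq_main2} that is exactly independent of the triangulation.
\end{rem}

\begin{rem}
We have not identified the root of unity $\zeta(K)$ in~\eqref{eq_main1}. We expect that it can be normalized to be the anomaly of a combinatorial framing. We also leave open whether the abelian factor can be removed from a single copy of the theory, and whether every modular category admits a state sum in the sense of Definition~\ref{def_local} after passing to a suitable power.
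\end{rem}

\end{document}
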